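\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,stmaryrd}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\mm}{\mathbf m}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ZG}{\Z_p \llbracket G \rrbracket}
\newcommand{\FG}{\F_p \llbracket G \rrbracket}

\begin{document}

\title{Power Savings for Cohomological Automorphic Forms on $GL_2$ of Arbitrary Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the cohomology of arithmetic lattices in a quaternion algebra over a number field $F$ with a complex place, as the weight of the coefficient system varies. The known unconditional bounds save a power of the smallest component of the weight. We save a power of the largest, provided that some rational prime has only one place above it in the maximal totally real subfield of $F$. For such fields this makes a conditional theorem of Marshall unconditional. The saving is in fact the whole of the largest component, up to a polynomial factor in the others, and under Marshall's hypothesis at an odd prime we remove this factor for every $F$. We also prove an unconditional bound which combines Fu's saving in the weight with Calegari and Emerton's saving in the level.
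\end{abstract}

\section{Introduction}

The cohomology $H^i(\Gamma,\rho)$ of an arithmetic lattice counts automorphic forms of cohomological type, and its dimension is trivially $\ll \dim \rho$. When the ambient group has no discrete series one expects to beat the trivial bound by a power, either as $\Gamma$ shrinks or as $\rho$ grows, but the trace formula is only known to save a logarithm (see for instance \cite{FGT}). Calegari and Emerton \cite{CE} used $p$-adic methods to save a power in $p$-congruence towers, with $\rho$ fixed.

For $SL_2$ and its inner forms over a number field $F$, the coefficient systems $\rho_d$ are indexed by tuples $d=(d_\sigma)$, with one entry for each embedding of $F$. Their dimension is $\Delta(d)=\prod (d_\sigma+1)$. Marshall \cite[Theorem 2]{M1} proved that a congruence lattice in $SL(2,\C)$ satisfies
\begin{equation}
\label{marshall}
\dim H^1(\Gamma,\rho_d) \ll \Delta(d)^{1-\delta}
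\end{equation}
for all $d$ and some $\delta>0$, assuming that the $\F_p$ cohomology of certain congruence towers grows sublinearly. In \cite{M2} he dispensed with this assumption and treated $SL_2$ over all fields which are not totally real, but the saving there is a power of the \emph{smallest} entry of $d$. (Some entries may be held fixed, with the implied constant depending on them.) Hu \cite{Hu} raised the exponent from $1/3-\epsilon$ to $1/2-\epsilon$ for parallel weights. Fu \cite{Fu} then proved the bound
\begin{equation}
\label{fu}
\dim H^i(\Gamma,\rho_d) \ll \frac{\Delta(d)}{\min_\sigma (d_\sigma+1)},
\end{equation}
which is sharp for Bianchi groups. Guerrero S\'anchez and Souza \cite{GS} have extended it beyond arithmetic groups.

The bound (\ref{fu}) saves a power of $\Delta(d)$ only if every entry of $d$ is at least a fixed power of the largest one. As far as we know, (\ref{marshall}) has therefore remained conditional for fields which admit cusp forms of non-parallel weight. We shall prove it unconditionally for a large class of these fields, of any signature, by working at a prime which does \emph{not} split. We also replace the minimum in (\ref{fu}) by a maximum under the assumption of \cite{M1}, and make (\ref{fu}) uniform in a congruence tower.

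\subsection{Power Savings in the Weight Aspect}

Throughout, $F$ is a number field of degree $n$ with at least one complex place, $F_0$ is its maximal totally real subfield, and $\Sigma$ is the set of embeddings $F\to\C$. Let $A/F$ be a quaternion algebra, possibly split, and let $\Gamma$ be an arithmetic subgroup of its group $A^1$ of elements of norm one. Each $\sigma\in\Sigma$ gives a map $\sigma:\Gamma\to SL(2,\C)$, and for $d\in\Z_{\ge0}^\Sigma$ we put
\begin{equation*}
\rho_d=\bigotimes_{\sigma\in\Sigma}\Sym^{d_\sigma}\circ\sigma .
\end{equation*}
Lattices in $SL(2,\C)$ arise when $F$ has one complex place and $A$ ramifies at all real places. The implied constants in our theorems depend only on $\Gamma$ and the auxiliary prime. Our main result is the following.

\begin{theorem}
\label{main}
Suppose that some rational prime has only one prime of $F_0$ above it. Let $k=\max_\sigma(d_\sigma+1)$, and let $R$ be the product of those $d_\sigma+1$ which are smaller than $k$. Then for all $i$ and $d$,
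\begin{equation*}
\dim H^i(\Gamma,\rho_d)\ll \Delta(d)\,\min\left\{ \frac{1}{k^{1/(3n)}},\ \frac{R^{3n+1}}{k}\right\}.
\end{equation*}
In particular, $\dim H^i(\Gamma,\rho_d)\ll\Delta(d)^{1-1/(3n^2)}$.
\end{theorem}

By Chebotarev's theorem the hypothesis holds if the Galois group of $F_0$ contains a cycle of length $|F_0:\Q|$. It therefore holds if $F_0$ is cyclic, has prime degree, or has full symmetric Galois group, and for every $F$ of degree at most $7$. If $|F:F_0|=2$ and only the largest weight varies, the second bound is $O(k)$, which is the number of forms that base change from $F_0$ supplies for suitable $\Gamma$.

We deduce theorem \ref{main} from a statement which applies to every field. Let $p$ be any prime and $\iota:\C\simeq\overline{\Q}_p$ an isomorphism. For $\p|p$, let $\Sigma_\p$ be the set of $\sigma$ for which $\iota\circ\sigma$ induces $\p$. Put $h_\p=3|F_\p:\Q_p|$ and $h=\max h_\p$. For nonempty $S\subset\Sigma$ define
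\begin{equation*}
k_S=\min_{\sigma\in S}(d_\sigma+1),\qquad R_S=\prod_{\sigma\notin S}(d_\sigma+1).
\end{equation*}

\begin{theorem}
\label{general}
If $S$ meets $\Sigma_\p$ for every $\p|p$, then for all $i$ and $d$,
\begin{equation*}
\dim H^i(\Gamma,\rho_d)\ll\Delta(d)\,\min\left\{\frac{1}{k_S^{1/h}},\ \frac{R_S^{h+1}}{k_S}\right\}.
\end{equation*}
\end{theorem}

The case $S=\Sigma$ is (\ref{fu}), of which we obtain a new proof.

\subsection{$p$-Congruence Towers}

In the next two theorems, $p$ is an odd prime which is totally split in $F$, and $A$ is split at all places above $p$. We identify each $A_\p$ with $M_2(\Q_p)$ so that $\Gamma$ maps into $SL(2,\Z_p)$, and write $\Gamma(\mathfrak a)$ for the resulting principal congruence subgroups.

\begin{theorem}
\label{sharp}
Fix $i$, and suppose that for one prime $\p|p$ we have
\begin{equation}
\label{condition}
\dim H^i(\Gamma(p\p^m),\F_p)=o(p^{3m})\quad\text{as } m\to\infty.
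\end{equation}
Then for all $d$,
\begin{equation}
\label{best}
\dim H^i(\Gamma,\rho_d)\ll\frac{\Delta(d)}{\max_\sigma(d_\sigma+1)}\le\Delta(d)^{1-1/n}.
\end{equation}
\end{theorem}

The assumption of \cite{M1} is (\ref{condition}) with $i=1$, for all $\p|p$. Our last theorem needs no such assumption.

\begin{theorem}
\label{hybrid}
For all $i$, $d$ and $m\ge0$,
\begin{equation*}
\dim H^i(\Gamma(p^m),\rho_d)\ll p^{(3n-1)m}\,\frac{\Delta(d)}{\min_\sigma(d_\sigma+1)}.
\end{equation*}
\end{theorem}

As $|\Gamma:\Gamma(p^m)|\asymp p^{3nm}$, the saving here is the product of the savings of \cite{CE} and \cite{Fu}. In those papers the constants depend on the weight and on the level respectively.

One would like to prove (\ref{best}) for every $F$ with no hypothesis, and we have not been able to do so. Theorem \ref{main} misses it by the factor $R^{3n+1}$ and by the condition on $F_0$. We also do not improve the exponent of (\ref{fu}) for parallel weights.

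We now describe the proofs. As in \cite{CE,M2,Fu}, the problem reduces to bounding the kernel of one element $a$ of an Iwasawa algebra. If the $p$-adic group $G$ involves all places above $p$, we may divide $a$ by a power of $p$ and assume that it is nonzero mod $p$. The difficulty is that at a split prime a single large weight only sees one factor of $G$, and (\ref{condition}) is needed to work with that factor alone. At a nonsplit prime the large weights see all of $G$. To exploit this, we give $\Sym^d$ the lattice of polynomials which are integral on the orbit of a \emph{generic} point of $\mathbb P^1$. The reduction of this lattice fills a positive proportion of the regular representation of a finite quotient of $G$.

The use of integer valued polynomials is taken from \cite{M1}, and our interpolation lemma is in the spirit of Amice \cite{Am}. We borrow the device of differentiating with respect to a generic point from the theory of $p$-adic differential equations \cite{DR}. Theorems \ref{sharp} and \ref{hybrid} use the symbol of the Casimir operator in a distribution algebra, as in \cite{AW,Fu}; see \cite{DPS,So} for related applications to Gelfand--Kirillov dimension. Our point there is that, at suitable radii, this symbol has no homogeneous factor.

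Section \ref{local} contains the results on Iwasawa algebras, section \ref{global} deduces the four theorems from them, and section \ref{examples} gives examples.

\section{$p$-Congruence Towers}
\label{local}

Fix $p$ and $\iota$, and normalise $|p|=1/p$. Choose a maximal order $\RR_\p\subset A_\p$ for each $\p|p$ and an integer $s\ge3$, and set
\begin{equation*}
G_{\p,m}=A_\p^1\cap(1+p^{s+m}\RR_\p).
\end{equation*}
The group $G_{\p,0}$ is uniform of dimension $h_\p$, and $G_{\p,m}$ is its subgroup of $p^m$th powers, of index $p^{h_\p m}$. We let $G$ be the product of the $G_{\p,0}$ over a nonempty set of primes above $p$. For a tuple $\mm=(m_\p)$ we put $G_\mm=\prod G_{\p,m_\p}$, and we write $G_m$ if all entries equal $m$.

Let $E/\Q_p$ be a large enough finite extension, with integers $\OO$. Each $\sigma\in\Sigma_\p$ gives an embedding $\sigma:A_\p\to M_2(E)$, which we may conjugate so that it maps $\RR_\p$ into $M_2(\OO)$. Put $W_S=\bigotimes_{\sigma\in S}\Sym^{d_\sigma}\circ\sigma$. The aim of this section is to prove two propositions.

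\begin{prop}
\label{kernel}
Let $G$ be the product over all $\p|p$, let $S$ meet every $\Sigma_\p$, and let $a\in\ZG$ be nonzero. For every $d$, and every continuous representation $V$ of $G$ over $E$ of finite dimension $R$,
\begin{equation*}
\dim\ker(a\,|\,W_S\otimes V)\ll_a R\dim W_S\cdot\min\{k_S^{-1/h},\ R^{h+1}k_S^{-1}\}.
\end{equation*}
\end{prop}

\begin{prop}
\label{split}
Let $p$ be odd and totally split in $F$, with $\RR_\p=M_2(\Z_p)$. Let $G$ have $t$ factors, let $S$ be the set of the corresponding $t$ embeddings, and let $a\in\FG$ be nonzero. For all $d$, $m$ and $R$, and every $B\in M_R(\ZG)$ which reduces mod $p$ to $aI_R$,
\begin{equation*}
\dim\ker\big(B\,|\,(W_S\otimes E[G/G_m])^R\big)\ll_a R\,p^{(3t-1)m}\dim W_S/k_S.
\end{equation*}
\end{prop}

\subsection{Pro-$p$ Group Rings}

We recall the following from \cite[Chapter 7]{DSMS}. Let $g_1,g_2,\ldots$ be the union of minimal generating sets of the factors of $G$, and put $b_l=g_l-1$. Every element of $\ZG$ or $\FG$ is uniquely a power series in the ordered monomials $b^\alpha$. Both rings are Noetherian domains, and so have skew fields of fractions. The graded ring of $\FG$ for the filtration by degree is the commutative polynomial ring in the symbols $Y_l$ of the $b_l$.

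If $\kappa$ is a field and $P\in\kappa[Y_1,\ldots,Y_r]$ is nonzero, then
\begin{equation}
\label{monomial}
\dim\kappa[Y]/(P,Y_1^{N_1},\ldots,Y_r^{N_r})\le\deg P\cdot\frac{N_1\cdots N_r}{\min N_l}.
\end{equation}
Indeed, the quotient is spanned by the monomials $Y^\alpha$ with all $\alpha_l<N_l$ which are not divisible by the leading monomial of $P$. This gives the following form of a theorem of Harris \cite{Ha}.

\begin{lemma}
\label{harris}
If $a\in\FG$ is nonzero and $\kappa$ has characteristic $p$, then
\begin{equation*}
\dim\ker(a\,|\,\kappa[G/G_\mm])\ll_a|G:G_\mm|\,p^{-\min\mm}.
\end{equation*}
\end{lemma}

\begin{proof}
If $g_l\in G_{\p,0}$, put $N_l=p^{m_\p}$, so that $b_l^{N_l}=0$ in $\kappa[G/G_\mm]$ and $\prod N_l=|G:G_\mm|$. The graded module of the cokernel of $a$ is then a quotient of the ring in (\ref{monomial}), with $P$ the symbol of $a$.
\end{proof}

\subsection{From a Complex to a Single Element}

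Let $\Gamma$ have a finite classifying complex with $n_j$ cells of dimension $j$. Then $H^*(\Gamma,M)$ is computed by a complex $\partial^j:M^{n_j}\to M^{n_{j+1}}$, where the $\partial^j$ are fixed matrices over $\Z[\Gamma]$. Suppose that $\Gamma$ maps to $G$ with dense image, and let $\Gamma_m$ be the preimage of $G_m$.

\begin{lemma}
\label{single}
Let $(K,\Lambda)$ be $(\Q_p,\ZG)$ or $(\F_p,\FG)$, and suppose that $\dim H^i(\Gamma_m,K)=o(|G:G_m|)$. Then for $j=i-1,i$ there are integers $r_j\ge0$, nonzero elements $a_j\in\Lambda$, and matrices $U_j$, $U_j'$ over $\Lambda$ such that
\begin{equation*}
U_j\partial^jU_j'=a_jI_{r_j},\qquad r_{i-1}+r_i=n_i.
\end{equation*}
\end{lemma}

\begin{proof}
Let $r_j$ be the rank of $\partial^j$ over the skew field of $\Lambda$, so that $r_{i-1}+r_i\le n_i$. Over this skew field we may solve $U\partial^jU'=I_{r_j}$. Clearing the denominators of $U$ on the left and those of $U'$ on the right gives the first equation.

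Likewise, $\partial^j$ factors through a space of dimension $r_j$ over the skew field, so there are nonzero $v,v'\in\Lambda$ such that $v\partial^jv'$ factors through $\Lambda^{r_j}$. The kernels of $v$ and $v'$ on $K[G/G_m]$ have dimension $o(|G:G_m|)$ by lemma \ref{harris}. (If $K=\Q_p$, first divide by a power of $p$ and reduce mod $p$.) The rank of $\partial^j$ with coefficients in $K[G/G_m]$ is therefore at most $(r_j+o(1))|G:G_m|$. By Shapiro's lemma,
\begin{equation*}
\dim H^i(\Gamma_m,K)\ge(n_i-r_{i-1}-r_i-o(1))|G:G_m|,
\end{equation*}
which gives the second equation.
\end{proof}

Suppose that the lemma applies with $K=\Q_p$, and let $M$ be a finite dimensional continuous representation of $G$ over $E$. The rank of $\partial^j$ with coefficients in $M$ is at least that of $a_jI_{r_j}$, so
\begin{equation}
\label{reduce}
\dim H^i(\Gamma,M)\le\sum_{j=i-1}^{i}r_j\dim\ker(a_j\,|\,M).
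\end{equation}

\subsection{Polynomials on a Generic Orbit}

We take the notation of proposition \ref{kernel}, and divide $a$ by a power of $p$ so that it is nonzero mod $p$. Realise $W_S$ as the polynomials in $z=(z_\sigma)_{\sigma\in S}$ of degree at most $d_\sigma$ in $z_\sigma$. In each variable the action is
\begin{equation}
\label{action}
(g^{-1}f)(z)=(g_{21}z+g_{22})^{d_\sigma}f(gz),\qquad gz=\frac{g_{11}z+g_{12}}{g_{21}z+g_{22}},
\end{equation}
where the $g_{ij}$ are the entries of $\sigma(g)$.

Let $w=(w_\sigma)_{\sigma\in S}$ be further indeterminates, and give $\KK=E(w)$ the Gauss absolute value. It is discretely valued, and its residue field $\kappa$ is infinite. For $\sigma\in S\cap\Sigma_\p$, the group $G_{\p,0}$ acts through $\sigma$ by isometries on the unit disc of $\KK$, and the factor $g_{21}z+g_{22}$ is congruent to 1 mod $p$ there. We have
\begin{equation*}
|gw_\sigma-w_\sigma|=\max(|g_{12}|,|g_{21}|,|g_{11}-g_{22}|).
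\end{equation*}
Since $\det\sigma(g)=1$ and $\sigma(g)\equiv1$ mod $p^3$, this is comparable to the largest entry of $\sigma(g)-1$. As $\sigma$ is an injective $\Q_p$-linear map on $A_\p$, there is an integer $c\ge0$ such that for all $m\ge0$ and $g\in G_{\p,0}$,
\begin{equation}
\label{metric}
\begin{aligned}
|gw_\sigma-w_\sigma|&\le p^{-m-3}&&\text{if } g\in G_{\p,m},\\
|gw_\sigma-w_\sigma|&>p^{-m-c}&&\text{if } g\notin G_{\p,m}.
\end{aligned}
\end{equation}

Let $\widetilde G$ be the product of one copy of $G_{\p,0}$ for each $\p$ and each $\sigma\in S\cap\Sigma_\p$, and define $\widetilde G_\mm$ in the same way. The group $G$ embeds diagonally in $\widetilde G$. Because $S$ meets every $\Sigma_\p$, the quotient $G/G_\mm$ acts freely on $\widetilde G/\widetilde G_\mm$. Let $X=\widetilde Gw=\prod X_\sigma\subset\KK^S$.

Fix a $G$-stable lattice $V^\circ\subset V$ and a basis of it, and give $V\otimes\KK$ the corresponding maximum norm. For $f\in\KK[z]\otimes V$ put
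\begin{equation*}
\|f\|=\max_{x\in X}|f(x)|.
\end{equation*}
We say that a nonzero $f$ is \emph{$\mm$-constant} if $|f(gg'w)-f(gw)|<\|f\|$ for all $g\in\widetilde G$ and $g'\in\widetilde G_\mm$.

\begin{lemma}
\label{interp}
Suppose that $f\neq0$ has degree less than $p^{h_\p m_\p}$ in $z_\sigma$ whenever $\sigma\in S\cap\Sigma_\p$, and put $\varrho_\sigma=p^{-m_\p-c}$. If $f=\sum_\alpha f_\alpha(z-x)^\alpha$ is its Taylor expansion at a point $x\in X$, then $|f_\alpha|\varrho^\alpha\le\|f\|$ for all $\alpha$. In particular, $f$ is $(\mm+c)$-constant.
\end{lemma}

\begin{proof}
Fix $\sigma$. Let $T\subset X_\sigma$ contain $x_\sigma$, and contain exactly one point of each closed disc of radius $\varrho_\sigma$ which meets $X_\sigma$. By (\ref{metric}), $T$ is finite and $|T|\ge p^{h_\p m_\p}$. The distance between points of two distinct discs depends only on the discs, and $G_{\p,0}$ permutes these discs transitively and isometrically. It follows that
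\begin{equation*}
\Pi=\prod_{y'\in T,\ y'\neq y}|y-y'|
\end{equation*}
is independent of $y\in T$. If $|z_\sigma-x_\sigma|\le\varrho_\sigma$, the product $\prod_{y'\neq y}|z_\sigma-y'|$ equals $\Pi$ when $y=x_\sigma$, and equals $\Pi\,|z_\sigma-x_\sigma|/|y-x_\sigma|<\Pi$ otherwise. The Lagrange polynomials of $T$ are therefore bounded by 1 on this disc.

Interpolating in each variable, we find that $|f(z)|\le\|f\|$ on the polydisc of radii $\varrho_\sigma$ about $x$. As $\kappa$ is infinite, this is equivalent to the stated bound on the coefficients. The last claim follows because $\widetilde G_{\mm+c}$ moves the coordinate $x_\sigma$ by less than $\varrho_\sigma$.
\end{proof}

Write $Z=\ker(a\,|\,W_S\otimes V)\otimes_E\KK$.

\begin{lemma}
\label{count}
If every nonzero element of a subspace $Z'\subset Z$ is $\mm$-constant, then
\begin{equation*}
\dim_\KK Z'\ll_a R\,|\widetilde G:\widetilde G_\mm|\,p^{-\min\mm}.
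\end{equation*}
\end{lemma}

\begin{proof}
Put $\overline V=V^\circ\otimes\kappa$. By (\ref{action}), the norm $\|\cdot\|$ on $W_S\otimes V\otimes\KK$ is $G$-invariant. The map sending $f$ in the unit ball to the reduction of the function $g\mapsto f(gw)$ is $G$-equivariant, with values in the locally constant functions $\widetilde G\to\overline V$. By continuity it commutes with $a$.

The unit ball of $Z'$ is a lattice, and its reduction injects under this map. The image has dimension $\dim Z'$, is killed by $a$, and lies in $\kappa[\widetilde G/\widetilde G_\mm]\otimes\overline V$. Now $\kappa[\widetilde G/\widetilde G_\mm]$ is a free $\kappa[G/G_\mm]$-module, and $\overline V$ has a filtration with $R$ trivial quotients because $G$ is pro-$p$. The dimension of the kernel of $a$ is subadditive in filtrations, so the result follows from lemma \ref{harris}.
\end{proof}

\subsection{Proof of Proposition \ref{kernel}}

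We begin with the first bound. It is linear in $R$, so we may move factors from $W_S$ to $V$ and assume that $S$ contains exactly one element $\sigma$ of each $\Sigma_\p$; this does not decrease $k_S$. Let $m_\p$ be the least integer with $p^{h_\p m_\p}\ge d_\sigma+1$. Then
\begin{equation*}
|\widetilde G:\widetilde G_{\mm+c}|\ll\dim W_S,\qquad p^{\min\mm}\ge k_S^{1/h}.
\end{equation*}
Every nonzero element of $Z$ is $(\mm+c)$-constant by lemma \ref{interp}, and lemma \ref{count} gives the bound.

For the second bound we allow any $S$, put $q=|S|$, and assume that $Z\neq0$. We shall show that if $Z$ is large, then it contains many elements which are close to polynomials of low degree. Write each $f\in Z$ as
\begin{equation}
\label{taylor}
f=\sum_\alpha c_\alpha(f)\,\frac{(z-w)^\alpha}{p^{|\alpha|}\alpha!},\qquad c_\alpha(f)\in V\otimes\KK,
\end{equation}
and define a second norm by $\|f\|_*=\max|c_\alpha(f)|$. Let $\overline Z\subset\bigoplus_\alpha\overline V$ be the reduction of the unit ball for this norm, so that $\dim_\kappa\overline Z=\dim Z$.

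Let $\nabla_\sigma$ be the derivative with respect to $w_\sigma$ with $z$ held fixed. It preserves $Z$, because $Z$ is defined over $E$. If $e_\sigma$ is the $\sigma$th unit vector, then
\begin{equation*}
c_\alpha(-p\nabla_\sigma f)=c_{\alpha+e_\sigma}(f)-p\,\frac{\partial c_\alpha(f)}{\partial w_\sigma}.
\end{equation*}
Differentiation does not increase the Gauss absolute value. Therefore $\overline Z$ is stable under the shifts $(c_\alpha)\mapsto(c_{\alpha+e_\sigma})$.

The coordinates of $\bigoplus_\alpha\overline V$ are indexed by pairs $(\alpha,l)$ with $1\le l\le R$. Order these first by $|\alpha|$, then lexicographically in $\alpha$, and then by $l$. The \emph{leading pair} of a nonzero vector is the largest at which it has a nonzero coordinate. The set $\mathcal L$ of leading pairs of elements of $\overline Z$ has $\dim Z$ elements, and they all satisfy $\alpha_\sigma\le d_\sigma$. Applying shifts, we see that if $(\alpha,l)\in\mathcal L$ and $0\le\beta\le\alpha$ coordinatewise, then $(\beta,l)\in\mathcal L$.

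Let $D\ge1$ be the largest integer for which $((D-1,\ldots,D-1),l)\in\mathcal L$ for some $l$, and fix such an $l$. Every element of $\mathcal L$ then has $\alpha_\sigma<D$ for some $\sigma$, and so
\begin{equation}
\label{stair}
\dim Z\le qRD\dim W_S/k_S.
\end{equation}
It remains to show that $D\ll R^{h+1}$.

For each $\beta\in\{0,\ldots,D-1\}^S$, choose an element of $Z$ with $\|\cdot\|_*=1$ whose reduction has leading pair $(\beta,l)$. These $D^q$ elements have independent reductions, and so form an orthonormal basis of their span $Z'$. Consequently, if $f\in Z'$ and $\|f\|_*=1$, then $|c_\beta(f)|=1$ for some $\beta$ with $|\beta|<qD$.

Let $L$ be the least positive integer such that
\begin{equation}
\label{L}
p^L>(p^{c+1}L)^{qD},
\end{equation}
so that $qD<L\ll D\log 2D$. Let $m_\p$ be the least integer with $p^{h_\p m_\p}\ge L$. Given $f\in Z'$ with $\|f\|_*=1$, let $f_0$ be the sum of the terms of (\ref{taylor}) with $|\alpha|<L$. We have $|z_\sigma-w_\sigma|\le p^{-3}$ on $X$, and $|p^{|\alpha|}\alpha!|\ge p^{-2|\alpha|}$, so that
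\begin{equation*}
\|f-f_0\|\le p^{-L}.
\end{equation*}
On the other hand, the coefficient of $(z-w)^\beta$ in $f_0$ has norm at least 1. Lemma \ref{interp} applies to $f_0$ with radii $\varrho_\sigma\ge(p^{c+1}L)^{-1}$, and together with (\ref{L}) it gives
\begin{equation*}
\|f_0\|\ge(p^{c+1}L)^{-qD}>p^{-L}.
\end{equation*}
Thus $\|f-f_0\|<\|f_0\|=\|f\|$. As $f_0$ is $(\mm+c)$-constant, so is $f$, and by scaling so is every nonzero element of $Z'$. Lemma \ref{count} now gives
\begin{equation*}
D^q\ll RL^{q-1/h}\ll R(D\log2D)^{q-1/h}.
\end{equation*}
Hence $D^{1/h}\ll R(\log2D)^q$, and so $D\ll R^{h+1}$. With (\ref{stair}) this completes the proof. \qed

\subsection{A Non-Conical Surface}

We now turn to proposition \ref{split}, and assume that $p$ is odd. Let $Y=(Y_e,Y_h,Y_f)$ be three variables, let $Y^p$ be the triple of their $p$th powers, and put
\begin{equation*}
Q(Y)=Y_h^2+4Y_eY_f,\qquad\phi(Y)=Q(Y-Y^p).
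\end{equation*}
Take $t$ such triples $Y^{(1)},\ldots,Y^{(t)}$, and write $\phi_j=\phi(Y^{(j)})$. Let $\xi_j$ and $\eta_j$ be the $e$ and $f$ coordinates of $Y^{(j)}-(Y^{(j)})^p$.

\begin{lemma}
\label{cone}
Let $P\in\F_p[Y^{(1)},\ldots,Y^{(t)}]$ be nonzero and homogeneous in each triple. Then for all positive integers $N_j$,
\begin{equation*}
\dim\F_p[Y^{(1)},\ldots,Y^{(t)}]/(P,\phi_j,\xi_j^{N_j},\eta_j^{N_j}:1\le j\le t)\ll_P\frac{\prod N_j^2}{\min N_j}.
\end{equation*}
\end{lemma}

\begin{proof}
We work over $\overline\F_p$. The homogeneous parts of $\phi$ are
\begin{equation*}
Q,\qquad-2(Y_h^{p+1}+2Y_eY_f^p+2Y_fY_e^p),\qquad Q^p.
\end{equation*}
A nonconstant homogeneous factor of $\phi$ would divide all three, and so would be a scalar multiple of the irreducible form $Q$. However, at the point $(1,2y,-y^2)$ of the cone $Q=0$, the middle part equals $4(y^p-y)^2$, which is not identically zero. Thus $\phi$ has no nonconstant homogeneous factor.

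The factors of a homogeneous polynomial are homogeneous, so no nonzero homogeneous polynomial vanishes on an irreducible component of the surface $\phi=0$. Applying this to one triple at a time, we see that $P$ does not vanish identically on any product of $t$ such components. The quotient $M$ of the polynomial ring by $(P,\phi_1,\ldots,\phi_t)$ therefore has Krull dimension less than $2t$.

As $\phi$ is monic in $Y_h$, the ring $M$ is a finitely generated module over the polynomial ring in the $2t$ variables $\xi_j,\eta_j$. It is then killed by a nonzero polynomial in these variables, and the lemma follows from (\ref{monomial}).
\end{proof}

\subsection{Proof of Proposition \ref{split}}

Here $G=H^t$, where $H\subset SL(2,\Z_p)$ is the principal congruence subgroup of level $p^s$. We take as generators of $H$ the elements $g_x=\exp(p^sx)$, for $x$ in the standard basis $\{e,h,f\}$ of $\mathfrak{sl}_2$. We are free to enlarge $E$; let $\varpi$ be its uniformiser, $\F$ its residue field, and $v$ the valuation with $v(p)=1$.

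We use the following result of Schneider and Teitelbaum \cite[Proposition 4.2 and Theorem 4.5]{ST}. Let $\pi\in E$ satisfy $0<v(\pi)<1$, and put $Y_x=(g_x-1)/\pi$. The Banach space with orthonormal basis the ordered monomials in the $Y_x$ is an algebra containing $\Z_p\llbracket H\rrbracket$. Its unit ball is a subring, whose reduction mod $\varpi$ is the commutative polynomial ring $\F[Y_e,Y_h,Y_f]$.

We shall apply this to the $j$th factor of $G$ with an element $\pi_j$ satisfying
\begin{equation*}
\pi_j^{p^{m_j}(p-1)}=-p,
\end{equation*}
for integers $m_j\ge m$ chosen below. Let $\DD$ be the completed tensor product of the resulting $t$ algebras and $\DD^\circ$ its unit ball, so that $\DD^\circ/\varpi=\F[Y^{(1)},\ldots,Y^{(t)}]$.

Each monomial occurring in $a$ has a multidegree in $\Z_{\ge0}^t$, which records its degree in each factor. Let $\nu$ be the lexicographically least of these. Fix $u$ with $p^u>|\nu|$, and put
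\begin{equation*}
m_j=\max(m,u)+(j-1)u.
\end{equation*}
Then $p^{m_j}\asymp_a p^m$ and $\sum v(\pi_j)\nu_j<1$. If $\mu\neq\nu$ is another multidegree occurring in $a$, and $j$ is the first index at which they differ, then
\begin{equation*}
\sum_lv(\pi_l)(\mu_l-\nu_l)\ge v(\pi_j)(1-p^{-u}|\nu|)>0.
\end{equation*}
It follows that $B'=B/\prod\pi_j^{\nu_j}$ has entries in $\DD^\circ$ and reduces to $PI_R$, where $P$ is the part of $a$ of multidegree $\nu$. The polynomial $P$ is homogeneous in each triple and depends only on $a$.

Let $M=W_S\otimes E[G/G_m]$, and write $d_j$ for the weight of the $j$th factor. Each eigenvalue of a generator $g_x$ on $M$ is the product of a $p^m$th root of unity and an element of $1+p^s\Z_p$. As $m_j\ge m$, each $Y_x^{(j)}$ acts topologically nilpotently, so the action of $\ZG$ on $M$ extends continuously to $\DD$.

Consider the elements
\begin{equation*}
L_x^{(j)}=p^{m_j}\pi_j^{-p^{m_j}}\log(1+\pi_jY_x^{(j)})\in\DD.
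\end{equation*}
In the logarithmic series the terms of degrees $p^{m_j}$ and $p^{m_j+1}$ have the same valuation, and every other term has larger valuation. We find that $L_x^{(j)}$ lies in $\DD^\circ$, with reduction $(Y_x^{(j)}-(Y_x^{(j)})^p)^{p^{m_j}}$. The logarithm of an operator of $p$-power order is zero, so $L_x^{(j)}$ acts on $M$ as $\theta_jx\otimes1$, where $\theta_j=p^{m_j+s}\pi_j^{-p^{m_j}}$ has positive valuation. Omitting the superscript $j$, we see that $M$ is killed by
\begin{equation*}
L_h^2+2L_eL_f+2L_fL_e-\theta_j^2d_j(d_j+2),\qquad L_e^{d_j+1},\qquad L_f^{d_j+1}.
\end{equation*}
These elements reduce to $\phi_j^{p^{m_j}}$, $\xi_j^{N_j}$ and $\eta_j^{N_j}$ respectively, where $N_j=p^{m_j}(d_j+1)$.

Let $M'=\End(W_S)\otimes E[G/G_m]$, with $G$ acting by left multiplication. This is a sum of $\dim W_S$ copies of $M$. It is generated by $1\otimes1$, because $W_S$ is absolutely irreducible under $G_m$. The cokernel $C$ of $B$ on $(M')^R$ is therefore a continuous quotient of $\DD^R$, and the image $C^\circ$ of $(\DD^\circ)^R$ is a lattice in it. The kernel of this quotient map contains $B'(\DD^\circ)^R$, and contains $y(\DD^\circ)^R$ for every $y$ which kills $M$. Hence $C^\circ/\varpi$ is a quotient of $R$ copies of
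\begin{equation*}
\F[Y^{(1)},\ldots,Y^{(t)}]/(P,\phi_j^{p^{m_j}},\xi_j^{N_j},\eta_j^{N_j}:1\le j\le t).
\end{equation*}
Filtering by the products of powers of the $\phi_j$, we break this ring into $\prod p^{m_j}$ pieces, each of which is a quotient of the ring in lemma \ref{cone} tensored with $\F$. Therefore
\begin{equation*}
\dim W_S\cdot\dim\ker(B\,|\,M^R)=\dim C\ll R\,\frac{\prod p^{m_j}N_j^2}{\min N_j}\ll R\,p^{(3t-1)m}\frac{(\dim W_S)^2}{k_S},
\end{equation*}
as required. \qed

\section{Power Savings in the Weight Aspect}
\label{global}

We return to the arithmetic lattice $\Gamma$, and let $G$ be the product over all $\p|p$. By strong approximation the closure of $\Gamma$ in $\prod A_\p^1$ is compact and open, so it contains $G$ if $s$ is large. Cohomology in characteristic zero can only grow on passing to a subgroup of finite index. We may therefore work with $\Gamma_0=\Gamma\cap G$, which is dense in $G$. It is torsion free, and has a finite classifying complex by \cite{BS}. Transporting coefficients by $\iota$, we have
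\begin{equation*}
\dim_\C H^i(\Gamma_m,\rho_d)=\dim_EH^i(\Gamma_m,W_\Sigma),\qquad\Gamma_m=\Gamma\cap G_m.
\end{equation*}

The group $A^1(F\otimes\mathbb R)$ has a factor $SL(2,\C)$, and so has no discrete series. In this situation \cite[Theorem 1.2]{CE}, applied to $\mathrm{Res}_{F/\Q}A^1$, states that
\begin{equation*}
\dim H^i(\Gamma_m,\Q)\ll|G:G_m|^{1-1/(3n)}
\end{equation*}
for every $i$. Lemma \ref{single} therefore applies with $K=\Q_p$, and (\ref{reduce}) holds for $\Gamma_0$ in every degree.

\subsection{Proof of Theorems \ref{general} and \ref{main}}

Write $W_\Sigma=W_S\otimes V$, where $V=W_{\Sigma\setminus S}$ has dimension $R_S$. Theorem \ref{general} follows from (\ref{reduce}) and proposition \ref{kernel}. \qed

\medskip

To prove theorem \ref{main}, call $d$ \emph{pure} if it is constant on the fibres of the restriction map from $\Sigma$ to the set of embeddings of $F_0$. Let $H^i_{\mathrm{cusp}}$ be the kernel of restriction to the cusp stabilisers, so that $H^i_{\mathrm{cusp}}=H^i$ if there are no cusps. By \cite[Proposition 1]{M1}, which rests on the vanishing theorem of Borel and Wallach, $H^i_{\mathrm{cusp}}(\Gamma_0,\rho_d)=0$ unless $d$ is pure.

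A cusp stabiliser in $\Gamma_0$ is an extension of a free abelian group of rank less than $n$ by a Zariski dense lattice $N\simeq\Z^n$ in the unipotent radical. The cohomology $H^*(N,\rho_d)$ agrees with that of the Lie algebra of the radical, and by the K\"unneth formula it has total dimension $2^n$. The cohomology of the cusps is therefore bounded independently of $d$. Thus $\dim H^i(\Gamma,\rho_d)\ll1$ if $d$ is not pure, which is stronger than the claim.

Now let $d$ be pure, and let $p$ have only one prime of $F_0$ above it. Then $\mathrm{Gal}(\overline\Q_p/\Q_p)$ acts transitively on the embeddings of $F_0$. Each $\Sigma_\p$ is an orbit of this group, and so meets every fibre of the restriction map. The set $S=\{\sigma:d_\sigma+1=k\}$ contains a fibre, and hence meets every $\Sigma_\p$. We may apply theorem \ref{general} with $k_S=k$, $R_S=R$ and $h\le3n$. The final assertion follows from $k\ge\Delta(d)^{1/n}$. \qed

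\begin{remark}
Proposition \ref{kernel} allows any continuous $V$, so we may include a permutation representation of $G$ in it. The first bound of theorem \ref{general} therefore holds uniformly for all subgroups $\Gamma'\subset\Gamma$ which contain some $\Gamma_m$, after multiplication by $|\Gamma:\Gamma'|$.
\end{remark}

\subsection{Proof of Theorem \ref{hybrid}}

Take $\RR_\p=M_2(\Z_p)$, so that $\Gamma_m=\Gamma(p^{s+m})$. By Shapiro's lemma,
\begin{equation*}
H^i(\Gamma_m,W_\Sigma)=H^i(\Gamma_0,W_\Sigma\otimes E[G/G_m]).
\end{equation*}
Apply (\ref{reduce}), and divide each $a_j$ by a power of $p$ so that it is nonzero mod $p$. Proposition \ref{split}, with $t=n$ and $R=1$, then gives the theorem for all levels divisible by $p^s$. The remaining levels follow by restriction to $\Gamma(p^s)$. \qed

\subsection{Proof of Theorem \ref{sharp}}

We keep $\Gamma_0=\Gamma(p^s)$, but now let $G=G_{\p,0}$ be the single factor at $\p$. The preimage of $G_m$ in $\Gamma_0$ is $\Gamma(p^s\p^m)$. This is a normal subgroup of $\Gamma(p\p^{m+s-1})$, and the quotient is a $p$-group of bounded order. Filtering the regular representation of the quotient by trivial modules, we deduce from (\ref{condition}) that
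\begin{equation*}
\dim H^i(\Gamma(p^s\p^m),\F_p)=o(p^{3m}).
\end{equation*}
Lemma \ref{single} therefore applies with $K=\F_p$. Lift the matrices $U_j$ and $U_j'$ which it provides to $\ZG$.

Given $d$, let $\sigma$ be an embedding at which $d_\sigma$ is largest. As $\mathrm{Aut}(\C)$ acts transitively on $\Sigma$, we may choose $\iota$ so that $\sigma\in\Sigma_\p$. Write $W_\Sigma=W_{\{\sigma\}}\otimes V$, where $V$ has dimension $R=\Delta(d)/(d_\sigma+1)$. In the standard basis of $V$, every $\gamma\in\Gamma_0$ acts by a matrix $V(\gamma)\in M_R(\Z_p)$ congruent to the identity mod $p$.

Let $\partial^j_V$ be the matrix over $\ZG$ obtained from $\partial^j$ by replacing each $\gamma$ with the block $V(\gamma)\gamma$. Its action on sums of copies of $W_{\{\sigma\}}$ is the differential with coefficients in $W_\Sigma$, and $\partial_V^j\equiv\partial^j\otimes I_R$ mod $p$. The matrix
\begin{equation*}
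B_j=(U_j\otimes I_R)\,\partial_V^j\,(U_j'\otimes I_R)
\end{equation*}
therefore reduces to $a_jI_{r_jR}$. By proposition \ref{split} with $t=1$ and $m=0$, its kernel has dimension $O(R)$. It follows that $\partial^j$ has rank at least $r_j\Delta(d)-O(R)$ with coefficients in $W_\Sigma$. Since $r_{i-1}+r_i=n_i$, we conclude that $\dim H^i(\Gamma_0,W_\Sigma)\ll R$. \qed

\section{Examples}
\label{examples}

\subsection{A Quartic Field}

Let $F=\Q(\sqrt[4]2)$, which has one complex place, and let $A$ be ramified at both real places, so that $\Gamma$ is a cocompact lattice in $SL(2,\C)$. The prime 3 is inert in $F_0=\Q(\sqrt2)$, and
\begin{equation*}
x^4-2\equiv(x^2+x+2)(x^2+2x+2)\pmod 3,
\end{equation*}
so $h=6$. For a pure weight, $d_\sigma+1$ takes values $k_1\ge k_2$ on the two fibres, and $\Delta(d)=k_1^2k_2^2$. Theorem \ref{general} gives
\begin{equation*}
\dim H^1(\Gamma,\rho_d)\ll\min\{k_1^2k_2,\ k_1^{11/6}k_2^2,\ k_1k_2^{16}\},
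\end{equation*}
where the first term is (\ref{fu}). The first two terms together show that (\ref{marshall}) holds unconditionally with $\delta=1/14$. When $k_2\asymp\log k_1$, the third term improves Fu's bound of $k_1^2\log k_1$ to $k_1(\log k_1)^{16}$.

\subsection{A Field with No Suitable Prime}

If $F_0=\Q(\sqrt{13},\sqrt{17})$, every rational prime has at least two primes of $F_0$ above it, and theorem \ref{main} does not apply. Let $k_1\ge k_2\ge k_3\ge k_4$ be the values of $d_\sigma+1$ on the four fibres of a pure weight. Choose $p$ whose Frobenius element exchanges the first and third embeddings of $F_0$, and hence also the second and fourth. The union of the first two fibres then meets every $\Sigma_\p$. Theorem \ref{general} saves a factor of $k_2^{1/(3n)}$, while (\ref{fu}) saves $k_4$. We do not know how to save a power of $k_1$ here without assuming (\ref{condition}).

\subsection{Bianchi Groups}

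Let $\Gamma=SL(2,\OO_F)$ with $F$ imaginary quadratic, and let $p$ be an odd split prime. Theorem \ref{hybrid} gives
\begin{equation*}
\dim H^1(\Gamma(p^m),\Sym^d\otimes\overline{\Sym}{}^d)\ll p^{5m}(d+1)
\end{equation*}
for all $m$ and $d$, against the trivial bound $p^{6m}(d+1)^2$. The exponent of $d$ is optimal, by the lower bound of \cite{FGT}.

\end{document}
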